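\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Short Kloosterman sums over every finite field]{Short Kloosterman sums over $\F_q[u]$ for every $q$ \\ and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain a power saving in incomplete Kloosterman sums over $\F_q[u]$ for every prime power $q$, every modulus $g$, and every interval of length at least $|g|^\epsilon$. This is Hooley's Hypothesis $R^*$ over function fields with a weaker exponent. For irreducible moduli and $\epsilon\le 1/2$, such a bound was known only for $q$ large in terms of $\epsilon$. We also treat exponential sums of rational functions to squarefree moduli. In place of \'etale cohomology we use a degeneration of the ring of functions on the interval, so no Betti numbers appear. Applications are given to the distribution of modular inverses and to short Kloosterman sums over primes.
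\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Prior work}

\subsubsection{Hooley's conjecture over $\Z$}

Hooley's work on the Brun--Titchmarsh theorem \cite{Ho72} and on the prime factors of $n^3+2$ \cite{Ho78} led him to Hypothesis $R^*$, whose main case is the following.

\begin{conj}\label{Hooley}
Let $\epsilon>0$. For integers $n\ge 1$, $a$, $b$ with $\gcd(b,n)=1$, and a set $\I$ of $X\le n$ consecutive integers,
\[
\sum_{\substack{x\in\I\\ \gcd(x,n)=1}} \exp\left(2\pi i\,\frac{ax+b\overline x}{n}\right)\ll_\epsilon X^{\frac12}n^\epsilon ,
\]
where $x\overline x\equiv 1 \bmod n$.
\end{conj}

Completing the sum and applying Weil's bound saves a power of $n$ when $X\ge n^{1/2+\epsilon}$. Shorter sums can be handled by van der Corput differencing if $n$ factors well \cite{GR,HB}. For prime $n$, the method of Karatsuba \cite{Ka,BG} saves a power of a logarithm in short intervals near the origin. A power saving for all intervals of length $n^{1/2}$ is not known.

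\subsubsection{Function fields}

Let $q$ be a power of a prime $p$, and put $|f|=q^{\deg f}$ for $f\in\F_q[u]$. An \emph{interval} of length $X=q^n$ is a set $\{f:\deg(f-f_0)<n\}$. We fix a nontrivial character $\psi$ of $\F_p$, write $\Tr$ for the trace from a finite field to $\F_p$, and put $e(\sum_j c_ju^j)=\psi(\Tr c_{-1})$ on $\F_q((u^{-1}))$. Whenever an inverse modulo $g$ appears in a sum, the terms for which it is undefined are omitted.

Sawin and Shusterman \cite{SS25}, extending their work \cite{SS22}, bound short sums of a wide class of trace functions to squarefree moduli $g$. For Kloosterman sums they get $O(X^{1/2}|g|^{\log_q4})$, which approaches Conjecture \ref{Hooley} as $q$ grows. The second factor estimates a sum of Betti numbers, and it forces $q$ to be large. With $m=\deg g$, the sharper estimate inside their proof is $3^n\binom mn$. For $n=\epsilon m$ this beats the trivial bound only if $q>9\epsilon^{-2}$. So for each fixed $q$ their method stops at a fixed power of $|g|$, and for small $q$ it does not improve on completion.

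The results below the completion range that do not need $q$ to be large concern bilinear or multilinear sums, see \cite{SZ,Ba}. An interval modulo an irreducible polynomial is an affine subspace of a finite field, and the estimation of exponential sums of rational functions over small affine subspaces is raised as an open problem in \cite[Section 8]{Os} and \cite[Section 4]{SZ}.

\subsection{Our results over function fields}

\subsubsection{Short exponential sums}

We remove all conditions on $q$ and on the modulus.

\begin{thm}\label{Main}
For every prime power $q$ and every $\epsilon>0$ there is $\delta>0$ with the following property. For all $g,a,b\in\F_q[u]$ with $g\neq0$ and $\gcd(b,g)=1$, and every interval $\I$ of length $X\ge|g|^\epsilon$,
\[
\sum_{f\in\I}e\left(\frac{af+b\overline f}{g}\right)\ll_{q,\epsilon}X|g|^{-\delta}.
\]
\end{thm}

For squarefree moduli the phase can be a general rational function.

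\begin{thm}\label{Rational}
For every prime power $q$, every $\epsilon>0$ and every $c\ge1$ there is $\delta>0$ with the following property. Let $g\in\F_q[u]$ be squarefree and let $a,b\in\F_q[u][T]$ have degree at most $c$ in $T$. Suppose that modulo each irreducible factor of $g$, the polynomial $b$ is nonzero and $a/b$ has a finite pole of order prime to $p$. Then for every interval $\I$ of length $X\ge|g|^\epsilon$,
\[
\sum_{f\in\I}e\left(\frac{a(f)\overline{b(f)}}{g}\right)\ll_{q,\epsilon,c}X|g|^{-\delta}.
\]
\end{thm}

The pole may lie in an algebraic closure of the residue field. Nothing is assumed at infinity, whereas \cite{SS25} requires slopes at most $1$ there.

Our exponent $\delta$ is small, see Remark \ref{Size}, and the exponent $\frac12$ of Conjecture \ref{Hooley} remains open for fixed $q$. When $q$ is large in terms of $\epsilon$ and \cite{SS25} applies, it gives a much better saving. It also covers multiplicative characters and sheaves of higher rank, which we do not treat.

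\subsubsection{Applications}

For simplicity we give applications only to irreducible moduli $\pi$. The second part of the next corollary is a version, for arbitrary intervals, of a question of Erd\H os and Graham that was answered over $\Z$ in \cite{Sh} for intervals starting at the origin.

\begin{cor}\label{Inverses}
For every $q$ and $\epsilon>0$ there are $\delta>0$ and $r\ge1$ such that the following hold as $|\pi|\to\infty$, uniformly over intervals $\I$ of length $X$ with $|\pi|^\epsilon\le X\le|\pi|$.
\begin{enumerate}
\item If $\pi\nmid b$ and $\mathcal J$ is an interval of length $Y$ with $|\pi|^{1-\delta}\le Y\le|\pi|$, then the congruence $f_1f_2\equiv b\bmod\pi$ has $(1+o(1))XY/|\pi|$ solutions in $\I\times\mathcal J$.
\item Every residue class modulo $\pi$ has $(1+o(1))X^r/|\pi|$ representations as $\overline{f_1}+\dots+\overline{f_r}$ with $f_1,\dots,f_r\in\I$.
\end{enumerate}
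\end{cor}

Next we insert the von Mangoldt function $\Lambda$ or the M\"obius function $\mu$.

\begin{cor}\label{Primes}
For every $q$ and $\epsilon>0$ there is $\delta>0$ such that for all $a,b$ with $\pi\nmid b$, and every power $X$ of $q$ with $|\pi|^\epsilon\le X\le|\pi|$,
\[
\sum_{\substack{f\ \mathrm{monic}\\|f|=X}}\Lambda(f)\,e\left(\frac{af+b\overline f}{\pi}\right)\ll_{q,\epsilon}X|\pi|^{-\delta}.
\]
The same holds with $\mu$ in place of $\Lambda$.
\end{cor}

For $\mu$ and $a=0$, this range was reached in \cite[Theorem 1.13]{SS22} for odd $q$ large in terms of $p$ and $\epsilon$. For general odd $q$, the range in \cite[Theorem 2.2]{Ba} is $X\ge|\pi|^{1/2+\epsilon}$, as in Bourgain's result over $\Z$ \cite{Bo}.

\subsubsection{Strategy of the proof of Theorem \ref{Main}}

Take $q=p$, $a=0$, and $g$ irreducible of degree $m$. We must show that a function $\Tr(b/x)$ on $\F_{p^m}$ is equidistributed on an affine subspace $A$ of dimension $\epsilon m$. It is enough to bound each level set from above by slightly more than $|A|/p$. The size of a level set is the dimension of a quotient of the ring of $\overline{\F_p}$-valued functions on $\F_{p^m}$. If we give the monomials weights and replace each defining equation by its leading part, this dimension can only grow.

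The monomial $x^v$ corresponds to the string of base $p$ digits of $v$, and the usual weight is the digit sum. Multiplication by $x^{p^j}$ raises it by at most $1$, so the equations of $A$ behave well. Multiplication by $x^{-p^j}$ can raise it enormously, since a borrow turns a long run of zeros into a run of digits $p-1$. We therefore count only a bounded number of digits in each such run. This makes $\Tr(b/x)$ behave like a polynomial of bounded degree. The price is that we must locate the long runs, which can almost always be done by reading far fewer than $\epsilon m$ digits. Any $\epsilon m$ of the functions $x^{p^j}$ are independent on an interval, and because of this the reading costs almost nothing in the dimension count. No other property of intervals is used.

We then adjust the weight at many well separated places, so that the leading part of $\Tr(b/x)$ becomes a sum of nonzero operators of square zero acting on different tensor factors. In characteristic $p$, such a sum has Jordan blocks of size $p$ on all but an exponentially small part of the space. Its cokernel therefore has relative dimension close to $1/p$, as required.

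Several ingredients have precedents. Bounding a level set through the dimension of a space of functions on it goes back to Smolensky \cite{Sm}, and Kopparty \cite{Ko} applied this to power maps on finite fields. Recently dimension arguments have given exponentially small correlation bounds against polynomials for functions built from independent blocks of variables \cite{CHL,More}. In particular, \cite{More} bounds the rank of a multiplication operator by means of a weight filtration and amplifies over the blocks, much as in our last step. Nawaz, Gong and Gupta \cite{NGG} used evenly spaced digits to stop borrows in their bound on the algebraic immunity of $\Tr(1/x)$. The calculus of Jordan blocks is classical, see \cite{HM}. The new ingredients are the weight and the cell decomposition of Section \ref{Weights}, which produce independent blocks for a function that does not come with any.

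\section{Weights on Digit Strings}\label{Weights}

Put $\K=\overline{\F_p}$. Let $\mathcal O$ be a finite product of finite fields $\kappa$ of characteristic $p$, let $\Gamma$ be the set of ring homomorphisms $\mathcal O\to\K$, and put $M=|\Gamma|$. We call the elements of $\Gamma$ \emph{positions}, and write $i+1$ for the composition of $i$ with the $p$th power map. Then $\Gamma$ is a disjoint union of cycles, one of length $[\kappa:\F_p]$ for each factor $\kappa$. Arcs such as $[i,j]$ and $[i,j)$ are taken along these cycles, and $[i,i)$ is empty.

We write $d_i$ for the position $i$ viewed as a function on $\mathcal O$, so $d_i^p=d_{i+1}$. A \emph{string} is an element $v$ of $\{0,\dots,p-1\}^\Gamma$. The monomials $d^v=\prod_id_i^{v_i}$ form a basis of the $\K$-valued functions on $\mathcal O$, since on each $\kappa$ they are the powers of one embedding with exponents $0,\dots,|\kappa|-1$. For $j$ on the cycle of $\kappa$ put $y_j=d_j^{|\kappa|-2}$. This equals $1/d_j$ wherever $d_j\neq0$.

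Fix integers $c\ge1$ and $\beta\ge c+10$, and assume that every cycle has length at least $\beta^2$. Let $B$ be a set of positions on one cycle, any two at distance at least $\beta^2$. For $b\in B$ put
\[
b^-=b-c-1,\qquad b^+=b+\beta+3,\qquad G_b=[b^--1,\ b^++\beta+2].
\]
We call $G_b$ a \emph{block}. It has at most $3\beta$ positions. The \emph{window} of a position $i$ is $J_i=[i-\beta,i]$, except that for each $b\in B$ two windows are longer by one position:
\[
J_{b+\beta}=[b-1,\ b+\beta],\qquad J_{b^++\beta+1}=[b^+,\ b^++\beta+1].
\]
No window meets two blocks. Let $\alpha(j)$ be the number of windows containing both $j-1$ and $j$, and let $\gamma(l)$ be the number of windows starting at $l$. Then
\begin{equation}\label{AlphaGamma}
\begin{aligned}
\alpha(j)&\le\beta+1,&&\text{with equality only if } j\in\{b,\,b^++1\}\text{ for some }b\in B,\\
\gamma(l)&\le2,&&\text{with equality only if } l\in\{b-1,\,b^+\}\text{ for some }b\in B.
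\end{aligned}
\end{equation}

\begin{defi}
A window is \emph{full} for $v$ if all digits of $v$ in it equal $p-1$. Let $\phi(v)$ be the number of full windows. The \emph{reduced string} $\tilde v$ has $\tilde v_i=0$ if $J_i$ is full, and $\tilde v_i=v_i$ otherwise. With $\theta=1/(2p)$, put
\[
\Omega(v)=\sum_{i\in\Gamma}v_i-\theta\sum_{b\in B}v_{b^-}v_{b^+},\qquad
w(v)=\Omega(\tilde v)+\frac{\theta}{2M}\,\phi(v).
\]
We call $w(v)$ the \emph{weight} of $v$.
\end{defi}

Raising one digit by $1$ raises $\Omega$ by an amount in $(\frac12,1]$. The last term of $w$ lies in $[0,\theta/2]$.

Define $v\oplus j$ by $d_jd^v=d^{v\oplus j}$. If all digits of $v$ on the cycle of $j$ equal $p-1$, then on this cycle $v\oplus j$ is $1$ at $j$ and $0$ elsewhere. Otherwise let $l$ be the first of the positions $j,j+1,\dots$ with $v_l<p-1$. Then $v\oplus j$ is obtained by replacing the digits on $[j,l)$ with zeros and raising $v_l$ by $1$. We say that the carry \emph{stops at} $l$.

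\begin{lem}\label{Carry}
Suppose that the carry stops at $l$. Then $\widetilde{v\oplus j}$ is obtained from $\tilde v$ by first raising the digit at $l$ by $1$, and then changing the digit from $p-1$ to $0$ at each position $i$ of the following two disjoint kinds:
\begin{enumerate}
\item $i\in[j,l)$ and $J_i$ is not full for $v$;
\item $J_i$ is full for $v\oplus j$ but not for $v$.
\end{enumerate}
There are at most $\alpha(j)+\gamma(l)$ such positions.
\end{lem}

\begin{proof}
A window that is full for $v$ avoids $l$, so if it meets $[j,l)$ then it ends there. Hence for $i\notin[j,l)$, a full window $J_i$ stays full. This gives the description.

A window of the first kind is not contained in $[j,l)$, so it contains $j-1$ and $j$. A window of the second kind contains $l$. If it does not start at $l$, then it contains $l-1$. In that case $l=j$, since $v\oplus j$ vanishes on $[j,l)$. So each window in question either contains $j-1$ and $j$, or starts at $l$.
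\end{proof}

\begin{lem}\label{Multiply}
We have $w(v\oplus j)\le w(v)+1$. Equality holds if and only if the following three conditions hold:
\begin{itemize}
\item $v_j<p-1$;
\item no window containing $j$ is full for $v\oplus j$;
\item if $j$ is one of $b^-,b^+$ for some $b\in B$, then $\tilde v$ vanishes at the other.
\end{itemize}
\end{lem}

\begin{proof}
If all digits on the cycle of $j$ equal $p-1$, then $\Omega$ of the reduced string grows by at most $1$ and $\phi$ drops, so the inequality is strict. Otherwise we use Lemma \ref{Carry}. If there is a position of either kind, the weight grows by at most $1-\frac12+\frac\theta2<1$. Suppose there is none, so no new window becomes full. If $l\ne j$, then $J_j$ was full and no longer is, so $\phi$ drops and the inequality is strict. If $l=j$, then $\phi$ is unchanged and $\tilde v_j$ is raised by $1$. This raises $\Omega$ by exactly $1$ if and only if the third condition holds.
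\end{proof}

Put $\sigma=(p-1)(\beta+3+\theta)-1$.

\begin{lem}\label{Divide}
Write $y_jd^v=d^{v'}$. Then $w(v')\le w(v)+\sigma$. Equality holds if and only if $j=b\in B$ and
\begin{equation}\label{Pattern}
\tilde v_{b^-}=p-1,\qquad v_{b-1}\ne p-1,\qquad v=0\text{ on }[b,b^+),\qquad v=p-1\text{ on }[b^+,\,b^++\beta+1].
\end{equation}
In that case $v'$ is obtained from $v$ by putting $p-1$ on $[b,b^+)$ and $p-2$ at $b^+$.
\end{lem}

\begin{proof}
We first show that $\Omega(\tilde v')-\Omega(\tilde v)\le\sigma-\theta$ unless $j=b\in B$ and \eqref{Pattern} holds. This gives $w(v')<w(v)+\sigma$ outside the stated case.

We have $v'\oplus j=v$ unless $v$ vanishes on the cycle of $j$. In that event $v'\oplus j$ has all digits $p-1$ on this cycle. It has the same reduced string as $v$, and it fails \eqref{Pattern} for $b=j$. So we may assume $v'\oplus j=v$. If all digits of $v'$ on the cycle equal $p-1$, then $\tilde v'\le\tilde v$ and we are done. Otherwise the carry for $v'$ stops at some $l$. Let $\mu_1$ be the number of positions in Lemma \ref{Carry}, applied to $v'$. Then
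\[
\Omega(\tilde v')-\Omega(\tilde v)=(p-1)\mu_1-1+\theta\mu_2,\qquad
\mu_2=\sum_{b\in B}\big(\tilde v_{b^-}\tilde v_{b^+}-\tilde v'_{b^-}\tilde v'_{b^+}\big),
\]
and $\mu_1\le\alpha(j)+\gamma(l)\le\beta+3$. We have $\tilde v_i\le\tilde v'_i$ for $i\neq l$, and $\tilde v_l\le\tilde v'_l+1$. So $\mu_2\le0$ unless $l$ is one of $b^-,b^+$ for some $b$, in which case $\mu_2$ is at most the digit of $\tilde v$ at the other. Hence the difference is at most $\sigma-\theta$ unless $\mu_1=\beta+3$ and $\mu_2=p-1$.

Suppose both equalities hold. By \eqref{AlphaGamma} we get $l=b^+$ for some $b$, and $\tilde v_{b^-}=p-1$. As $v$ vanishes on $[j,l)$, the position $j$ lies in $(b^-,b^+]$, so $j=b$ by \eqref{AlphaGamma}. Every window counted by $\alpha(b)$ or $\gamma(b^+)$ must contribute to $\mu_1$. For the two longer windows, this says that $v_{b-1}\ne p-1$ and that $v=p-1$ on $[b^+,b^++\beta+1]$. Thus \eqref{Pattern} holds.

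Conversely, if $j=b$ and \eqref{Pattern} holds, then $v'$ is as described, $\mu_1=\beta+3$, and $\mu_2=p-1$. In passing from $v$ to $v'$, the two windows starting at $b^+$ stop being full and the windows $J_{b+\beta+1},J_{b+\beta+2}$ become full. So $\phi$ is unchanged and $w(v')=w(v)+\sigma$.
\end{proof}

Next we partition the strings according to their long runs. Let $\Gamma^\circ$ be the complement of the blocks. Choose $S\subseteq\Gamma^\circ$ that contains both neighbors of every block and meets every arc of length $\beta$ contained in $\Gamma^\circ$. We can do so with $|S|\le2M/\beta+2|B|\le4M/\beta$.

Fix an ordering of $\Gamma$, and read digits of a string as follows. First read those in $S$, in order. Then, as long as some unread position of $\Gamma^\circ$ is adjacent to a read position with digit $p-1$, read the first such position. A \emph{cell} is the set of all strings giving the same sequence of answers. A cell $C$ is defined by prescribing the digits on the set $Q_C$ of read positions, all other digits being arbitrary. In particular
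\begin{equation}\label{Kraft}
\sum_Cp^{-|Q_C|}=1.
\end{equation}
Put $U_C=\Gamma^\circ\setminus Q_C$, and order the cells lexicographically by their sequences of answers.

\begin{lem}\label{Cells}
The cells have the following properties.
\begin{enumerate}
\item There are at most $(p\beta)^{8M/\beta}$ cells.
\item A window that meets $U_C$ is not full for any string in $C$.
\item If $v'_i\ge v_i$ for all $i\in\Gamma^\circ$, then the cell of $v'$ does not precede that of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
A read position with digit different from $p-1$ either lies in $S$, or borders a maximal run of digits $p-1$ that contains a point of $S$. There are at most $2|S|$ such positions. So each cell contains a string with at most $8M/\beta$ digits different from $p-1$. The number of these strings is at most $\sum_{j\le8M/\beta}\binom Mjp^j\le(p\beta)^{8M/\beta}$, which proves (1).

For (2), let the window $J$ contain $i\in U_C$. The maximal arc of $J\cap\Gamma^\circ$ through $i$ either equals $J$ or borders a block, so it meets $S$. It therefore contains a read position adjacent to an unread one. Since the reading has stopped, the digit at that read position is not $p-1$.

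For (3), the readings of $v$ and $v'$ visit the same positions up to and including the first at which the answers differ, and there $v'$ has the larger digit.
\end{proof}

\section{Degeneration of Level Sets}

To accommodate repeated factors of the modulus, we allow our rational functions to depend polynomially on extra variables $Z=(Z_1,\dots,Z_s)$. For squarefree moduli only $s=0$ is needed.

\begin{defi}
A \emph{phase of degree at most $c$} over $\kappa$ is a quotient $R=R_1/R_2$ with $R_1\in\kappa[T,Z]$ and $0\ne R_2\in\kappa[T]$, where $s$ and the total degrees of $R_1,R_2$ are at most $c$. We define $t_R$ on $\kappa^{1+s}$ to be $\psi(\Tr R)$ where $R_2\neq0$, and $0$ elsewhere. The phase is \emph{degenerate} if $R=R_3^p-R_3+P$ for some $R_3\in\kappa(T)[Z]$ and $P\in\kappa[T,Z]$.
\end{defi}

Suppose that each factor $\kappa$ of $\mathcal O$ is given a phase $R_\kappa$ with $s_\kappa$ extra variables. Let $A$ be a finite affine space over $\F_p$, with an $\F_p$-affine map to $\prod_\kappa\kappa^{1+s_\kappa}$. For a position $i$ on the cycle of $\kappa$, composing the $1+s_\kappa$ projections to $\kappa$ with $i$ gives affine functions
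\[
x_i,\ z_{i,1},\ \dots,\ z_{i,s_\kappa}\colon A\to\K.
\]
We call them the \emph{coordinates at $i$}. We say that $A$ is \emph{$n$-independent} if any $n$ coordinates, at any positions, have linear parts that are linearly independent over $\K$. The symbol $\E$ denotes an average.

\begin{thm}\label{Core}
For every prime $p$ and all integers $c,K\ge1$ there is $\delta>0$ with the following property. Suppose that every $\kappa$ has degree at least $n$ over $\F_p$, that $M\le Kn$, and that $A$ is $n$-independent. Suppose that the phases $R_\kappa$ have degree at most $c$ and are not all degenerate. Then for every polynomial $P\colon A\to\F_p$ of degree at most $c$,
\[
\E_A\ \psi(P)\prod_\kappa t_{R_\kappa}\ll_{p,c,K}p^{-\delta n}.
\]
\end{thm}

We need three lemmas. Given a phase $R$ of degree at most $c$, let $D$ be the product of $T-\xi$ over all $\xi$ in the $\F_p$-span of the roots of $R_2$. Then $D\in\kappa[T]$ is monic, additive and separable, of degree $p^a$ with $0\le a\le c$, and $R_2$ divides $D^{p^c}$.

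\begin{lem}\label{NormalForm}
We can write
\[
R=R_3^p-R_3+P+\frac{H}{D^{p^c}},\qquad \deg_TH<(p^c-p^{c-1})\deg D,
\]
where $R_3\in\kappa[T,Z,1/D]$, and $P,H\in\kappa[T,Z]$ have degree $O_{p,c}(1)$.
\end{lem}

\begin{proof}
After subtracting a polynomial, $R$ vanishes at $T=\infty$. Dividing the numerator of $R$ over $D^{p^c}$ by $D^{p^c-p^{c-1}}$ gives $R=R'+R''$. Here $R'$ has denominator $D^{p^{c-1}}$, and $R''=H/D^{p^c}$ satisfies the required bound on $\deg_TH$. Thus $R''$ vanishes at infinity to order greater than $p^{c-1}\deg D$. If $R'\neq0$, then $R'$ and $R$ vanish there to the same order, which lies between $1$ and $p^{c-1}\deg D$. Replace $R$ by $(R')^p+R''$. This again has denominator $D^{p^c}$, and it vanishes to higher order. After at most $p^{c-1}\deg D$ replacements we have $R'=0$.
\end{proof}

Let $W$ be a finite-dimensional vector space graded by real weights. Suppose that an operator $\Phi$ on $W$ raises weights by at most a specified amount. Its \emph{leading part} $\widehat\Phi$ is its component that raises weights by exactly that amount. If amounts are added under composition, the leading part of a product is the product of the leading parts. In particular, commuting operators have commuting leading parts.

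\begin{lem}\label{Semicontinuity}
For any such operators $\Phi_1,\dots,\Phi_r$ we have
\[
\dim W\Big/\sum_j\Phi_jW\ \le\ \dim W\Big/\sum_j\widehat\Phi_jW.
\]
\end{lem}

\begin{proof}
The subspace $\sum_j\widehat\Phi_jW$ is graded. Let $W'$ be a graded complement to it. Modulo $W'+\sum_j\Phi_jW$, every homogeneous vector is congruent to a sum of vectors of smaller weight. By induction on the weight, $W=W'+\sum_j\Phi_jW$.
\end{proof}

\begin{lem}\label{Jordan}
Let $W=W_0\otimes\dots\otimes W_r$ over $\K$, and let $\Theta=\Theta_0+\dots+\Theta_r$, where $\Theta_j$ acts on $W_j$. Suppose that $\Theta_0^p=0$, and that $\Theta_j\ne0$, $\Theta_j^2=0$ and $\dim W_j\le L$ for $j\ge1$. Then
\[
\dim W/\Theta W\le\left(\frac1p+\Big(1-\frac4{p^2L}\Big)^r\right)\dim W.
\]
\end{lem}

\begin{proof}
Put $[k]=\sin(k\pi/p)/\sin(\pi/p)$. Then $[0]=[p]=0$, and $1\le[k]\le k$ for $0<k<p$. For a space with an operator whose $p$th power vanishes, let $\chi$ be the sum of $[k]$ over the sizes $k$ of its Jordan blocks. Counting the blocks gives $\dim W/\Theta W\le\frac1p\dim W+\chi(W)$.

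For $1\le k\le p$, consider multiplication by $x+y$ on $\K[x,y]/(x^2,y^k)$. Its cokernel has dimension $\min(2,k)$, and we have $(x+y)^k=kxy^{k-1}$ and $(x+y)^{k+1}=0$. So its blocks have sizes $k+1$ and $k-1$ if $k<p$, and sizes $p$ and $p$ if $k=p$. It follows that tensoring with a block of size $2$ multiplies $\chi$ by $2\cos(\pi/p)$, which is at most $2-4/p^2$. Hence tensoring with $W_j$ for $j\ge1$ multiplies $\chi$ by at most $\dim W_j-4/p^2$. Since $\chi(W_0)\le\dim W_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Core}]
We may assume that $n$ is large in terms of $p,c,K$.

\emph{Step 1: rewriting the phase.}
Apply Lemma \ref{NormalForm} to each $R_\kappa$. Expand $H$ in the products $T^{k_1}D^{k_2}Z^{k_3}$, where $k_1<p^a$, $k_2<p^c-p^{c-1}$, and $k_3$ is a vector of exponents. Write all exponents in base $p$ and apply the embedding $j-c$. This turns $H$ into a polynomial $H_j$ over $\K$, with all exponents less than $p$, in the variables $d_{j-c},\dots,d_{j-1}$ and in the set of coordinates
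\[
\Xi_j=\{x_i:j-c\le i<j-c+a\}\cup\{z_{i,k}:j-c\le i<j-c+c_1,\ 1\le k\le s_\kappa\}.
\]
Here $c_1=O_{p,c}(1)$, and $d_i$ stands for the image of $D$ under $i$. Different products give different monomials. The bound on $k_2$ shows that \emph{the exponent of $d_{j-1}$ in $H_j$ is at most $p-2$}.

Some phase is nondegenerate, so not all $H_j$ vanish. Let $\nu$ be the largest total degree of an $H_j$. It is attained at every position of some cycle $\Gamma_0$.

Let $\mathcal R$ be the ring of $\K$-valued functions on $\mathcal O\times A$. We regard $d_i,y_i$ as functions on the first factor and the coordinates as functions on the second. Let $P_1$ be the sum of $P$ and the traces of the polynomials denoted by $P$ in Lemma \ref{NormalForm}. It is a polynomial of degree $O_{p,c}(1)$ on $A$. Put
\[
F=P_1+\sum_{j\in\Gamma}H_jy_j\in\mathcal R.
\]
Evaluating each $D$ at the first projection to its field $\kappa$ gives a map $A\to\mathcal O$. Its graph is cut out by the equations $d_i=\lambda_i$ for $i\in\Gamma$, where $\lambda_i$ is a linear combination of $x_i,\dots,x_{i+a}$. Both $x_i$ and $x_{i+a}$ have nonzero coefficients in $\lambda_i$, because $D$ is separable and monic.

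On this graph $F$ takes values in $\F_p$, and it equals $P+\sum_\kappa\Tr R_\kappa$ at the points where no $D$ vanishes. By $n$-independence, the image of $A$ under each first projection has dimension at least $n$. So the remaining points form a proportion at most $Kp^{c-n}$ of $A$. It therefore suffices to prove that for every $\zeta\in\F_p$, the number $N_\zeta$ of points of the graph with $F=\zeta$ satisfies
\begin{equation}\label{Goal}
N_\zeta\le\Big(\frac1p+O(p^{-\delta n})\Big)|A|.
\end{equation}
Indeed the $N_\zeta$ sum to $|A|$, so matching lower bounds follow. As $\mathcal R$ is a product of copies of $\K$,
\[
N_\zeta=\dim\mathcal R\big/\big(F-\zeta,\ d_i-\lambda_i:i\in\Gamma\big).
\]

\emph{Step 2: parameters.}
Put $n_1=n/(4(c+1)^2)$. We use Section \ref{Weights}, with $B$ a set of $\lfloor n/\beta^2\rfloor$ positions of $\Gamma_0$ spaced $\beta^2$ apart. We fix $\beta\ge c+c_1+10$, depending only on $p,c,K$, so large that
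\begin{equation}\label{Parameters}
\sigma>\deg P_1,\qquad \sum_{b\in B}|G_b|\le\frac{3n}\beta\le\frac{n_1}2,\qquad (p\beta)^{8Kn/\beta}\le p^{n_1/4}.
\end{equation}
For $b\in B$, all variables of $H_b$ are then at positions in $G_b$.

\emph{Step 3: passing to leading parts.}
Let $\tau_1,\dots,\tau_N$ be an affine coordinate system on $A$ over $\F_p$. The products $d^v\tau^k$ with $k\in\{0,\dots,p-1\}^N$ form a basis of $\mathcal R$. We give them the weights $w(v)+k_1+\dots+k_N$, and identify the span of the $\tau^k$ with the vector space
\[
\mathcal T=\K[\tau_1,\dots,\tau_N]/(\tau_1^p,\dots,\tau_N^p).
\]
Multiplication by an affine function on $A$ raises weights by at most $1$. Its leading part is multiplication in $\mathcal T$ by its linear part. Every linear form has vanishing $p$th power in $\mathcal T$, so any basis of the linear forms can play the role of the $\tau$'s in the description of $\mathcal T$.

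By Lemmas \ref{Multiply} and \ref{Divide}, multiplication by $d_i$ and by $y_j$ raises weights by at most $1$ and $\sigma$ respectively. The equality cases in these lemmas describe $\hat d_i$ and $\hat y_j$. In particular $\hat d_i^{\,p}=0$, $\hat y_j^{\,2}=0$, and $\hat y_j=0$ for $j\notin B$. So multiplication by $F-\zeta$ raises weights by at most $\nu+\sigma$, and its leading part is
\[
\Theta=\sum_{b\in B}\Theta_b,\qquad\Theta_b=\hat y_b\widehat H_b.
\]
Here $\widehat H_b$ is the degree $\nu$ part of $H_b$, evaluated at the leading parts of its variables. All these operators commute, so $\Theta_b^2=0$. Note that $\Theta$ does not depend on $\zeta$.

None of the leading parts lowers a digit in $\Gamma^\circ$. By Lemma \ref{Cells}(3), they are all triangular with respect to the decomposition $\mathcal R=\bigoplus_CW_C$, where $W_C$ is spanned by the $d^v\tau^k$ with $v$ in the cell $C$. We apply Lemma \ref{Semicontinuity} once for the weight above, and once more for the grading that gives the $j$th cell weight $-j$. Keeping the same names for the diagonal parts of our operators on $W_C$, we get
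\begin{equation}\label{CellSum}
N_\zeta\le\sum_C\dim W_C\Big/\Big(\Theta W_C+\sum_{i\in\Gamma}(\hat d_i-\hat\lambda_i)W_C\Big).
\end{equation}

\emph{Step 4: the structure of a cell.}
Let $E_b$ be the vector space whose basis is the set of digit strings on $G_b$. Then
\[
W_C=\bigotimes_{i\in U_C}\K[d_i]/(d_i^p)\ \otimes\ \bigotimes_{b\in B}E_b\ \otimes\ \mathcal T.
\]
For $i\in Q_C$ the operator $\hat d_i$ is zero, since raising a read digit leaves the cell. For $i\in U_C$ it is multiplication by $d_i$ on its own factor, by Lemmas \ref{Multiply} and \ref{Cells}(2). A window meeting $G_b$ either meets $U_C$, and is then never full, or lies in $G_b\cup Q_C$. So within $C$, whether it is full depends only on the digits in $G_b$. It follows that $\hat y_b$, and $\hat d_i$ for $i\in G_b$, act on the factor $E_b$ alone.

If $\Phi$ is an operator on a space $W$ with $\Phi^p=0$, then the cokernel of $x-\Phi$ on $\K[x]/(x^p)\otimes W$ is naturally $W$. Hence the relations $\hat d_i=\hat\lambda_i$ for $i\in U_C$ reduce $W_C$ to $\bigotimes_bE_b\otimes\mathcal T$.

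Now let $Q\subseteq Q_C$ have at most $n_1/2$ elements, and put
\[
\Sigma=Q\cup\bigcup_{b\in B}G_b,\qquad\Sigma^+=\bigcup_{i\in\Sigma}[i,i+c].
\]
By \eqref{Parameters} we have $|\Sigma^+|\le n/(4(c+1))$. So $\Sigma^+$ contains no whole cycle, and the coordinates at its positions have independent linear parts. The forms $\hat\lambda_i$ for $i\in\Sigma$ are then independent, because along each maximal arc of $\Sigma^+$ their last terms $\hat x_{i+a}$ are distinct. We include them in a basis of the linear forms and use the same fact about cokernels, now with $x=\hat\lambda_i$ and $\Phi=\hat d_i$. This shows that
\begin{equation}\label{Dimension}
W_{C,Q}=W_C\Big/\sum_{i\in U_C\cup\Sigma}(\hat d_i-\hat\lambda_i)W_C\qquad\text{has dimension}\qquad p^{N-|Q|}.
\end{equation}

For each cell with $|Q_C|>n_1/2$, take $Q$ of size $\lfloor n_1/2\rfloor$. By \eqref{Dimension}, Lemma \ref{Cells}(1) and \eqref{Parameters}, these cells contribute at most $p^{N+1-n_1/4}$ to \eqref{CellSum}.

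\emph{Step 5: the remaining cells.}
Suppose $|Q_C|\le n_1/2$, and take $Q=Q_C$. The term of $C$ in \eqref{CellSum} is the dimension of the cokernel of $\Theta$ on $W_{C,Q}$.

Write $\mathcal T$ as a tensor product with one factor for each maximal arc of $\Sigma^+$, generated by the linear parts of the coordinates on that arc, and one further factor. Group each $E_b$ with the arc containing $G_b$. Each of the operators $\Theta_b$, and $\hat d_i-\hat\lambda_i$ for $i\in\Sigma$, acts on the factor of its own arc. So $W_{C,Q}$ inherits this tensor decomposition.

Call $b\in B$ \emph{isolated} if its arc contains no other point of $B$. If $b$ is not isolated, then $\Sigma^+$ contains $[b,b+\beta^2)$ or $[b-\beta^2,b)$. This happens for at most $2|\Sigma^+|/\beta^2\le n/(4\beta^2)$ points. So at least $n/(2\beta^2)$ points are isolated.

Let $b$ be isolated. We claim that the forms $\hat\lambda_i$, for $i\in\Sigma$ on its arc, together with the linear parts of the elements of $\Xi_b$, are independent. If a relation involves some $\hat\lambda_i$ with $i\ge b-c$, then for the last such $i$, the form $\hat x_{i+a}$ occurs in no other term. If it involves some $\hat\lambda_i$ with $i<b-c$, then for the first such $i$, the form $\hat x_i$ occurs in no other term. This proves the claim. Extending these forms to a basis, we find that the factor of $W_{C,Q}$ belonging to this arc is the tensor product of
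\[
W_b=E_b\otimes\K[\Xi_b]/(\xi^p:\xi\in\Xi_b)
\]
with another space, and that $\Theta_b$ acts on $W_b$ alone. We have $\dim W_b\le L$ for some $L=p^{O_c(\beta)}$.

We check that $\Theta_b\ne0$ on $W_b$. Let $v$ be the string on $G_b$ that equals $p-1$ at $b^-$ and on $[b^+,b^++\beta+1]$, and is zero elsewhere. Let $k$ be the vector of exponents of $d_{b-c},\dots,d_{b-1}$ in a monomial of $H_b$, so $k_{b-1}\le p-2$. Every window meeting $[b^-,b-1]$ contains $b^--1$ or $b-1$. At these two positions the digits of $v+k$ are less than $p-1$. Hence $\hat d^{\,k}$ sends $v$ to $v+k$ by Lemma \ref{Multiply}, and $v+k$ satisfies \eqref{Pattern}. By Lemma \ref{Divide}, $\hat y_b$ sends these strings to distinct basis vectors. So the monomials of degree $\nu$ in $H_b$ contribute distinct basis vectors to $\Theta_b(v\otimes1)$. There is at least one such monomial, so $\Theta_b\neq0$.

The sum of the $\Theta_b$ over points that are not isolated acts on the remaining tensor factors, and its $p$th power is zero. Lemma \ref{Jordan} therefore bounds the term of $C$ in \eqref{CellSum} by
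\[
p^{N-|Q_C|}\left(\frac1p+\Big(1-\frac4{p^2L}\Big)^{n/(2\beta^2)}\right).
\]
Summing with \eqref{Kraft}, and adding the contribution from Step 4, we obtain \eqref{Goal}.
\end{proof}

\begin{remark}\label{Size}
For fixed $p$ and $c$, one can satisfy \eqref{Parameters} with $\beta=O(K\log2K)$. So Theorem \ref{Core} holds with $\delta=\exp(-O_{p,c}(K\log2K))$.
\end{remark}

\section{Proof of Theorems \ref{Main} and \ref{Rational}}

Theorem \ref{Core} handles the large irreducible factors of the modulus. The other factors are removed by van der Corput differencing, as in \cite{GR,HB}. Put $\Delta_ht(y)=t(y+h)\overline{t(y)}$, where the bar denotes complex conjugation.

\begin{lem}\label{Differencing}
Let $V_1,\dots,V_r$ be subgroups of a finite abelian group $V$, with $r\ge1$. Let $t_0,\dots,t_r\colon V\to\mathbb C$ be bounded by $1$, with $t_j$ invariant under $V_j$ for $j\ge1$. Then
\[
|\E_V\,t_0\cdots t_r|^{2^r}\le\E_{h_1\in V_1,\dots,h_r\in V_r}\,\E_V\,\Delta_{h_1}\cdots\Delta_{h_r}t_0.
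\]
\end{lem}

\begin{proof}
With $t'=t_0\cdots t_{r-1}$, the Cauchy--Schwarz inequality gives
\[
|\E_V\,t't_r|^2\le\E_{y\in V}|\E_{h\in V_r}t'(y+h)|^2=\E_{h\in V_r}\E_V\Delta_ht'.
\]
This is the case $r=1$. The general case follows by H\"older's inequality and induction.
\end{proof}

\begin{lem}\label{Congruence}
For every nonzero $\Phi\in\F_p[Y_1,\dots,Y_r]$ there is $\delta>0$ such that for all irreducible $\pi$ and all $k\ge1$, the proportion of points modulo $\pi^k$ at which $\Phi$ vanishes is $O_\Phi(|\pi|^{-\delta k})$.
\end{lem}

\begin{proof}
We induct on $r$, and may assume that $\Phi$ has degree $d\ge1$ in $Y_1$. By induction we may discard the points where its leading coefficient has $\pi$-adic valuation at least $k/2$. At the other points, factor $\Phi$ as a polynomial in $Y_1$ over an algebraic closure of the completion at $\pi$. If $\Phi\equiv0\bmod\pi^k$, then $Y_1-\xi$ has valuation greater than $k/(2d)$ for one of the $d$ roots $\xi$. This holds for a proportion at most $d|\pi|^{-k/(2d)}$ of the values of $Y_1$.
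\end{proof}

We prove both theorems together, taking $c=2$ for Theorem \ref{Main}. All constants may depend on $q,\epsilon,c$. By the Chinese Remainder Theorem, the summand is a product over $\pi^k\,\|\,g$ of functions $t_\pi$ modulo $\pi^k$, of the following forms.
\begin{itemize}
\item If $k=1$, then $t_\pi=t_R$ for a phase $R$ in the variable $T$ alone, of degree at most $c$, with a finite pole of order prime to $p$.
\item If $k\ge2$, then $t_\pi(f)=e((a_\pi f+b_\pi\overline f)/\pi^k)$ with $\pi\nmid b_\pi$, and $t_\pi$ vanishes on multiples of $\pi$.
\end{itemize}
Put $m=\deg g$, $X=q^n$ and $K=\lceil1/\epsilon\rceil$. After subdividing the interval we may assume $n\le m\le Kn$, and we may assume that $n$ is large. We need to show that the average of $\prod_\pi t_\pi$ over $\I$ is exponentially small in $n$. Put
\[
\ell=8K+1,\qquad r=\ell(p-1),\qquad\eta=\frac1{64Kp^{2\ell}}.
\]

Call $\pi^k\,\|\,g$ \emph{small} if $\deg\pi^k\le n/8$. There are at most $8K$ other prime powers. We call such a prime power \emph{large} if $\deg\pi\ge\eta n$, and \emph{deep} otherwise. Group the small prime powers into pairwise coprime products of degree at most $n/4$, all but at most one of degree greater than $n/8$. There are at most $8K+1\le r$ of these. We list them as $g_1,\dots,g_r$, adding copies of $1$ as needed.

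For deep $\pi^k$ put $v_\pi=\lceil k/p^\ell\rceil$, and let $g'$ be the product of the $\pi^{v_\pi}$. Then $\deg g'\le m/p^\ell+8K\eta n\le n/4$. The interval is a disjoint union of progressions
\[
f=f_1+g'y,\qquad y\in V=\{y:\deg y<n-\deg g'\},
\]
and we treat each of them separately. We may assume that $f_1$ is coprime to $g'$, since otherwise the summand vanishes. For deep $\pi^k$ we then have
\begin{equation}\label{Expansion}
\overline f\equiv\sum_{j<p^\ell}(-g')^j\,\overline{f_1}^{\,j+1}\,y^j\mod\pi^k.
\end{equation}
The monomial $y^j$ is a product of additive functions of $y$, and their number is the digit sum of $j$. This number is $r$ for $j=p^\ell-1$, and is less than $r$ for smaller $j$. In particular, the product of the deep factors is $\psi(P(y))$ for a polynomial $P\colon V\to\F_p$ of degree at most $r$.

Let $V_j$ be the group of multiples of $g_j$ in $V$. Its elements are equidistributed modulo every polynomial of degree at most $n/2$ that is coprime to $g_j$. Write $h=(h_1,\dots,h_r)$, and $\omega\cdot h=\sum_j\omega_jh_j$ for $\omega\in\{0,1\}^r$. In each of three cases we bound the right hand side of Lemma \ref{Differencing}.

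\medskip
\emph{Case 1: there is a large prime power.} Let $t_0$ be the product of the large and the deep factors.

For large $\pi^k$ we have $k\le K/\eta$. Put $\kappa=\F_q[u]/(\pi)$. Taylor expansion at the class of $u$ identifies $\F_q[u]/(\pi^k)$ with $\kappa[\varpi]/(\varpi^k)$, and hence with $\kappa^k$. If $k\ge2$, then $t_\pi=t_R$, where $R$ is the coefficient of $\varpi^{k-1}$ in
\[
a'f+b'/f,\qquad f=T+Z_1\varpi+\dots+Z_{k-1}\varpi^{k-1},
\]
for some $a',b'\in\kappa[\varpi]/(\varpi^k)$ with $b'$ a unit. This phase has bounded degree. It equals $(a'(0)-b'(0)T^{-2})Z_{k-1}$ plus terms that do not involve $Z_{k-1}$.

For any $k$, differencing replaces $R$ by a phase $R_h$ of bounded degree, the alternating sum of the translates of $R$ by the polynomials $g'\,\omega\cdot h$. Let $\xi$ be a finite pole of $R$, of order prime to $p$ if $k=1$. For all but a proportion $O(|\pi|^{-1}+q^{-n/2})$ of the $h$, no translate with $\omega\ne0$ has a pole at $\xi$. We claim that $R_h$ is then nondegenerate. Suppose that $R_h=R_3^p-R_3+P'$ with $P'$ a polynomial. By changing $P'$ we may assume that $R_3$ vanishes at $T=\infty$. If $k=1$, then $R_3^p-R_3$ has a pole of order prime to $p$. If $k\ge2$, then it has degree exactly $1$ in $Z_{k-1}$. Both are impossible.

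Let $A=V$, mapped to the product of the spaces $\kappa^k$ by $y\mapsto f_1+g'y$. We check that $A$ is $n_0$-independent for $n_0=\lfloor\eta n/(2K)\rfloor$. The space $V\otimes_{\F_p}\K$ is a direct sum, over the embeddings $\iota\colon\F_q\to\K$, of copies of the space of polynomials over $\K$ of degree less than $n-\deg g'$. A position is a pair consisting of some $\iota$ and a root of $\iota(\pi)$, for a large $\pi^k$. The linear parts of its coordinates are the first $k$ Taylor coefficients of $\iota(g')y$ at this root, where $y$ is the component in the summand $\iota$. The polynomial $\iota(g')$ does not vanish at the root. Any $n_0$ positions carry at most $n/2$ coordinates, and these are independent by Hermite interpolation.

Each $\kappa$ has degree at least $n_0$ over $\F_p$, and the sum of these degrees is $O(n_0)$. So Theorem \ref{Core} bounds the average over $V$ for all but an exponentially small proportion of the $h$, as required.

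\medskip
\emph{Case 2: there is a deep prime power but no large one.} Let $t_0$ be the product of the deep factors.

Taking $r$ differences kills the linear term $a_\pi f$, and all terms of \eqref{Expansion} but the last. It turns $y^{p^\ell-1}$ into
\[
\Phi(h)=((p-1)!)^\ell\sum h_1^{p^{i_1}}\cdots h_r^{p^{i_r}},
\]
where the sum is over the sequences $(i_1,\dots,i_r)$ containing each of $0,\dots,\ell-1$ exactly $p-1$ times. So $t_\pi$ turns into $e(b'\Phi(h)/\pi^{w_\pi})$, where $\pi\nmid b'$ and $w_\pi=k-v_\pi(p^\ell-1)$. Since $k>1/(8\eta)$, we have $k/(2p^\ell)\le w_\pi\le v_\pi$.

The product of the $\pi^{w_\pi}$ divides $g'$, so the average over $h$ is a product of complete averages modulo these prime powers. Let $\Phi_1(h_2,\dots,h_r)$ be the coefficient of $h_1$ in $\Phi$. It is a nonzero polynomial over $\F_p$. Averaging over shifts of $h_1$ by multiples of $\pi^{\lceil w_\pi/2\rceil}$ leaves only the $h$ with $\Phi_1\equiv0\bmod\pi^{\lfloor w_\pi/2\rfloor}$. As $w_\pi\deg\pi\gg n$, Lemma \ref{Congruence} gives the required bound.

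\medskip
\emph{Case 3: all prime powers are small.} Here $g'=1$. Since $m\ge n$, one of the $g_j$ has degree greater than $n/8$. Call it $g_0$, replace it by $1$ in the list, and put $t_0=\prod_{\pi\mid g_0}t_\pi$.

The right hand side of Lemma \ref{Differencing} is a product, over $\pi^k\,\|\,g_0$, of complete averages over $f$ and $h$ modulo $\pi^k$. If $k=1$, then for all but a proportion $O(|\pi|^{-1})$ of the $h$, the function $R_h$ has a pole of order prime to $p$. For such a rational function of bounded degree, Weil's bound \cite[Theorem 2]{MM} states that the average of $t_{R_h}$ is $O(|\pi|^{-1/2})$. If $k\ge2$, averaging over shifts of $f$ by multiples of $\pi^{\lceil k/2\rceil}$ leaves only the points where
\[
\sum_\omega(-1)^{\omega_1+\dots+\omega_r}(f+\omega\cdot h)^{-2}\equiv0\mod\pi^{\lfloor k/2\rfloor}.
\]
The left hand side is a nonzero rational function over $\F_p$, because its terms have distinct poles. We apply Lemma \ref{Congruence} to its numerator.

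So each factor is $O(|\pi|^{-\delta k})$ for some fixed $\delta>0$. The number of irreducible factors of $g_0$ is $o(n)$, so the product is at most $q^{o(n)}|g_0|^{-\delta}$. This completes the proof of both theorems. \qed

\section{Proof of Corollary \ref{Inverses}}

Let $\delta_0$ be the exponent given by Theorem \ref{Main}. The interval $\I$ has $X+O(1)$ elements prime to $\pi$. The image of $\mathcal J$ modulo $\pi$ is a coset of a subgroup of index $|\pi|/Y$. We detect whether $b\overline{f_1}$ lies in this coset by averaging over the additive characters that are trivial on the subgroup. The number of solutions in (1) is then
\[
\frac{(X+O(1))Y}{|\pi|}+O\big(X|\pi|^{-\delta_0}\big),
\]
so we can take $\delta=\delta_0/2$. By orthogonality of all additive characters, the number of representations in (2) is
\[
\frac{(X+O(1))^r}{|\pi|}+O\big(X^r|\pi|^{-r\delta_0}\big),
\]
so we can take any integer $r>1/\delta_0$. \qed

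\section{Proof of Corollary \ref{Primes}}

Write $X=q^n$ and $t(f)=e((af+b\overline f)/\pi)$. Let $\mathcal M_j$ be the set of monic polynomials of degree $j$, which is an interval of length $q^j$. Vaughan's identities for $\Lambda$ and $\mu$ \cite[Propositions 13.4 and 13.5]{IK} are formal convolution identities, so they hold in $\F_q[u]$. With both parameters equal to $X^{1/3}$, they express either of our sums as $O(n)$ sums
\[
\Sigma=\sum_{f_1\in\mathcal M_j}\ \sum_{f_2\in\mathcal M_{n-j}}\alpha(f_1)\gamma(f_2)\,t(f_1f_2),\qquad j\le2n/3.
\]
Here $|\alpha|,|\gamma|\le X^{o(1)}$ by the divisor bound, and either $\gamma$ is constant or $j\ge n/3$.

Let $\delta_0$ be the exponent given by Theorem \ref{Main} for $\epsilon/3$. If $\gamma$ is constant, we apply that theorem to the sum over $f_2$ and get $\Sigma\ll X^{1+o(1)}|\pi|^{-\delta_0}$. If $j\ge n/3$, the Cauchy--Schwarz inequality gives
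\[
|\Sigma|^2\le X^{o(1)}q^{n-j}\sum_{f_1,f_1'\in\mathcal M_j}\left|\sum_{f_2\in\mathcal M_{n-j}}e\left(\frac{a(f_1-f_1')f_2+b(\overline{f_1}-\overline{f_1'})\overline{f_2}}\pi\right)\right|.
\]
As $j<\deg\pi$, distinct $f_1,f_1'$ have distinct inverses modulo $\pi$. So Theorem \ref{Main} applies to every term off the diagonal, and
\[
|\Sigma|^2\ll X^{2+o(1)}\big(X^{-1/3}+|\pi|^{-\delta_0}\big).
\]
Since $|\pi|^\epsilon\le X\le|\pi|$, both cases save a power of $|\pi|$. \qed

\begin{thebibliography}{99}

\bibitem{Ba} C. Bagshaw, \emph{Bilinear Kloosterman sums in function fields and the distribution of irreducible polynomials}, arXiv:2401.10399.

\bibitem{Bo} J. Bourgain, \emph{More on the sum-product phenomenon in prime fields and its applications}, Int. J. Number Theory 1 (2005), 1--32.

\bibitem{BG} J. Bourgain, M. Z. Garaev, \emph{Sumsets of reciprocals in prime fields and multilinear Kloosterman sums}, Izv. Math. 78 (2014), 656--707.

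\bibitem{CHL} E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal, E. Viola, \emph{Exponential correlation bounds for polynomials}, arXiv:2609.28839.

\bibitem{GR} S. W. Graham, C. J. Ringrose, \emph{Lower bounds for least quadratic non-residues}, Analytic Number Theory, Progr. Math. 85 (1990), 269--309.

\bibitem{HM} C. Han, P. Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. 214 (1993), 119--135.

\bibitem{HB} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. 82 (2001), 554--596.

\bibitem{Ho72} C. Hooley, \emph{On the Brun--Titchmarsh theorem}, J. Reine Angew. Math. 255 (1972), 60--79.

\bibitem{Ho78} C. Hooley, \emph{On the greatest prime factor of a cubic polynomial}, J. Reine Angew. Math. 303/304 (1978), 21--50.

\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Ka} A. A. Karatsuba, \emph{Fractional parts of functions of a special form}, Izv. Math. 59 (1995), 721--740.

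\bibitem{Ko} S. Kopparty, \emph{On the complexity of powering in finite fields}, Proc. 43rd STOC (2011), 489--498.

\bibitem{More} \emph{More on correlation bounds for polynomials}, preprint, arXiv:2612.35847.

\bibitem{MM} C. J. Moreno, O. Moreno, \emph{Exponential sums and Goppa codes I}, Proc. Amer. Math. Soc. 111 (1991), 523--531.

\bibitem{NGG} Y. Nawaz, G. Gong, K. C. Gupta, \emph{Upper bounds on algebraic immunity of Boolean power functions}, Fast Software Encryption, Lecture Notes in Comput. Sci. 4047 (2006), 375--389.

\bibitem{Os} A. Ostafe, \emph{Polynomial values in affine subspaces of finite fields}, arXiv:1410.1252.

\bibitem{SS22} W. Sawin, M. Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, Invent. Math. 229 (2022), 751--927.

\bibitem{SS25} W. Sawin, M. Shusterman, \emph{Short sums of trace functions over function fields and their applications}, arXiv:2512.24080.

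\bibitem{Sh} I. E. Shparlinski, \emph{On a question of Erd\H os and Graham}, Arch. Math. 78 (2002), 445--448.

\bibitem{SZ} I. E. Shparlinski, A. Zumalac\'arregui, \emph{Sums of inverses in thin sets of finite fields}, arXiv:1611.07647.

\bibitem{Sm} R. Smolensky, \emph{Algebraic methods in the theory of lower bounds for Boolean circuit complexity}, Proc. 19th STOC (1987), 77--82.

\end{thebibliography}

\end{document}
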